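\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}
\def\R{{\mathbb R}}
\def\C{{\cal C}}
\def\J{{\cal J}}
\def\RR{{\cal R}}
\def\N{{\cal N}}
\def\U{{\cal U}}
\def\F{{\cal F}}
\def\D{{\cal D}}
\def\Q{{\cal Q}}
\def\OO{{\cal O}}
\def\B{{\cal B}}
\def\bfx{{\bf x}}
\def\bfw{{\bf w}}
\def\bfe{{\bf e}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\div{{\rm div}}
\def\Lip{{\rm Lip}}
\def\endproof{\hfill$\Box$\goodbreak\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\begin{document}
\title{\bf Failure of Generic Regularity for Scalar Conservation Laws in Several Space Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} By Schaeffer's theorem, a convex conservation law on the line has a piecewise smooth solution for generic smooth data. We show that generic piecewise smoothness fails for scalar conservation laws in every dimension $d\ge2$. If $d\geq 3$, for an open set of fluxes and an open set of smooth initial data, the entropy solution is nowhere $\C^1$ on a ball in space-time. If $d=2$, for open sets of fluxes and data, the singular set has infinite length in a bounded region. Moreover, for every nondegenerate flux in dimension $d\ge 3$, including the Burgers flux, an open set of smooth data produces a shock with infinitely many edges. These singularities are generated by closed loops of interacting shocks.

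{\bf Key words:} Scalar conservation laws; generic data; Schaeffer's theorem; interaction of shock fronts.

\section{Introduction}
\label{s:1}

This paper deals with the scalar conservation law
\begin{equation}\label{CL}
u_t+\div\, F(u)~=~0,\qquad\quad t>0,\quad \bfx\in\R^d,
\end{equation}
\begin{equation}\label{ic}
u(0,\bfx)~=~u_0(\bfx),
\end{equation}
where the flux $F:\R\to\R^d$ and the datum $u_0$ are $\C^\infty$. By a solution we always mean the entropy solution of Kruzhkov \cite{K}.

When $d=1$ and $F$ is uniformly convex, particular smooth data can produce infinitely many shocks in a bounded region. Schaeffer \cite{S} proved that such data are exceptional: for generic $u_0$, the solution is smooth outside a locally finite family of smooth curves. One would like a similar picture in several dimensions, in which a generic solution is described by the birth, the motion and the interaction of finitely many smooth fronts. Bressan, Chen and Huang \cite{BCH1,BCH2} pursued this goal for a pressureless gas in the plane. In that case the equations for the fronts are not hyperbolic, and the solutions they construct are local and analytic.

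No such obstacle is present for (\ref{CL}). The Cauchy problem is globally well posed, and a shock front obeys a transport equation. The scalar law is thus the basic test case for a multidimensional theory of generic singularities. For generic smooth data, one can ask three questions.
\begin{itemize}
\item[(i)] Are the shock fronts piecewise smooth?
\item[(ii)] Is the solution smooth outside a locally finite family of Lipschitz hypersurfaces?
\item[(iii)] Is the solution at least of class $\C^1$ on an open dense set?
\end{itemize}
We show that all three answers are negative. By an {\it open set of data} we mean a nonempty subset of $\C^\infty_c(\R^d)$ which is open for some $\C^k$ norm. A property that fails on such a set cannot be generic. Our results are the following.
\begin{itemize}
\item Property (iii) fails in every dimension $d\ge3$. For an open set of fluxes and an open set of data, there is a ball in space-time where $u$ is Lipschitz continuous, but where the points of non-differentiability are dense (Theorem~\ref{t:2}). When $d$ is large, this happens also for the Burgers flux $F(u)=(u^2/2,\ldots,u^{d+1}/(d+1))$.
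\item Property (ii) fails already for $d=2$, again for open sets of fluxes and data (Theorem~\ref{t:2}).
\item Property (i) fails on an open set of data for {\it every} flux such that $F'',F''',F''''$ are linearly independent at some point. It also fails for the planar flux $(-u^4,\,u^2-u^3)$ and all nearby fluxes (Theorem~\ref{t:1}).
\end{itemize}
We do not settle (iii) for $d=2$, and our construction does not cover the planar Burgers flux.

The mechanism is easy to describe. An edge in a shock front travels along the front, and is handed over to the outgoing fronts at each interaction. In several dimensions three fronts can form the sides of a triangle, each one being produced from the previous one at a vertex. An edge then runs around the triangle, and at each turn it leaves a copy of itself on a shock that exits. If the triangle shrinks to a point, infinitely many turns occur in finite time. If there are two loops instead of one, the copies can be dense. Finally, when such a rough front hits a suitable smooth shock, a rarefaction fan opens, whose level sets are copies of the rough front.

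Section~\ref{s:2} collects the basic facts on shock fronts. In Section~\ref{s:3} we show that every strictly admissible shock arises from smooth data in a stable way. Section~\ref{s:4} describes two patterns of planar shocks, containing one and two loops. Their perturbations are constructed in Section~\ref{s:5}, and are used as barriers for solutions with smooth data in Section~\ref{s:6}. The two theorems are stated and proved in Section~\ref{s:7}.

For the general program of describing generic singularities of solutions to PDEs, see \cite{Damon,G1}. In one space dimension, further positive results were obtained in \cite{GS}, in \cite{D} for a flux with one inflection point, and in \cite{BC} for a variational wave equation. The closest antecedent of the present paper is the work of Caravenna and Spinolo \cite{CS}. They showed that Schaeffer's theorem fails for a $3\times3$ system on the line, by making waves bounce infinitely often between two approaching shocks. Our shrinking loop plays a similar role. Their reflections, however, require several characteristic families.

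For scalar laws in the plane, Riemann problems were studied by Guckenheimer \cite{G2} and by Zhang and Zheng \cite{ZZ}. Lindquist \cite{L} discussed the piecewise smoothness of their solutions, and its breakdown for particular fluxes. These works concern piecewise constant data. The birth of a multidimensional scalar shock was analyzed in \cite{N,YZ}, and non-planar shocks between constant states are described in \cite{Se}. The measure-theoretic structure of arbitrary entropy solutions is the subject of \cite{DOW}.

\section{Evolution of a shock front}
\label{s:2}

Setting $X=(t,\bfx)$ and $P(u)=(u,F(u))$, equation (\ref{CL}) becomes $\div_X P(u)=0$. We are free to multiply $P$ by a positive constant. We can also make affine changes of $X$ that preserve the family of hyperplanes $\{t={\rm const}\}$ and the direction of time.

Our data will have the form $u_0=\bar u_0+\omega$, where $\bar u_0$ is smooth and bounded. The perturbation $\omega$ is smooth and supported in a fixed, arbitrarily large ball. The expressions ``$\omega$ small" and ``$\omega\to0$" refer to the $\C^\infty$ topology. All our conclusions concern a bounded region of space-time. By finite speed of propagation, if they hold for all small $\omega$, then cutting off $\bar u_0$ far away yields an open set of data.

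For a constant $v$, we call {\it stream} the solution $u^v$ with initial datum $v+\omega$. On any bounded time interval it is smooth for small $\omega$, and $u^v\to v$ as $\omega\to0$.

Consider a bounded function which is a locally Lipschitz solution outside finitely many Lipschitz hypersurfaces. At a point of jump, call $a<b$ its traces and $N$ the normal pointing toward the state $b$. Set $q=N\cdot P$. Testing with the entropies $(u-k)^\pm$, one finds that the function is an entropy
\begin{equation}\label{subsup}
\hbox{subsolution if}\quad q\geq q(b)~\hbox{ on }[a,b],\qquad\quad
\hbox{supersolution if}\quad q\geq q(a)~\hbox{ on }[a,b],
\end{equation}
at a.e.~point of jump. It is a solution if both conditions hold. Lipschitz manifolds of codimension 2 play no role here. We shall use Kruzhkov's comparison principle \cite{K}: a subsolution which initially lies below a supersolution on some set remains below it on the domain of determinacy of that set.

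A jump is {\it strictly admissible} if
\begin{equation}\label{sa}
q(a)=q(b),\qquad q>q(a)~\hbox{ on }~]a,b[\,,\qquad q'(a)>0>q'(b).
\end{equation}
Among the jumps that satisfy the Rankine-Hugoniot condition $q(a)=q(b)$, this is an open condition.

For a front separating two smooth solutions $a(X),b(X)$, the Rankine-Hugoniot condition says that the front is a union of integral curves of the vector field $P(b)-P(a)$. We call these curves the {\it trajectories} of the front. A front has an {\it edge} at a point if, near this point, it is the graph of the maximum or the minimum of two smooth functions which agree at the point and have different gradients there.

\section{Formation of shock fronts}
\label{s:3}

In this section we write $\bfx=(\xi,y')\in\R\times\R^{d-1}$, and the equation as
\begin{equation}\label{qG}
u_t+q(u)_\xi+\div_{y'}G(u)~=~0.
\end{equation}
A pair $a<b$ is {\it admissible} if the jump with $a$ on the left and $b$ on the right of a plane $\xi=\sigma t$ is strictly admissible, for some $\sigma$. An admissible pair is {\it attainable} if there are a time $T_0$ and a smooth profile $\Theta:\R\to[a,b]$, equal to $a$ near $-\infty$ and to $b$ near $+\infty$, with the following property.
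\begin{itemize}
\item[] {\it For small $\omega$, the solution with datum $\Theta(\xi)+\omega$ coincides at time $T_0$ with $u^a$ for $\xi<\phi(y')$ and with $u^b$ for $\xi>\phi(y')$. Here $\phi$ is smooth, and converges in $\C^\infty$ to a constant as $\omega\to0$.}
\end{itemize}
By following the trajectories of the front, the same property then holds at any later time.

\begin{lemma}\label{l:att}
Every admissible pair is attainable.
\end{lemma}

{\bf Proof.} {\bf 1.} Assume first that $q''<0$ on $[a,b]$. Choose $\Theta$ so that $\alpha\doteq-q'(\Theta)$ is locally constant for $|\xi|>1$, while $\xi\alpha''(\xi)<0$ for $0<|\xi|<1$ and $\alpha'''(0)<0$.

For $\omega=0$ the solution is smooth up to the time $t_*=1/\alpha'(0)$. For $t>t_*$ the map $\xi\mapsto\xi-t\alpha(\xi)$ has exactly two critical points. By the equal area rule there is a single shock, located strictly between the two critical values. Hence the states on both sides extend smoothly across it. By some time $T_0$, all characteristics starting in $[-2,2]$ have entered the shock.

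For small $\omega$, the method of characteristics yields small perturbations of these smooth branches. It thus suffices to construct the front near its birth, on a neighborhood independent of $\omega$. Afterwards it is continued along its trajectories.

{\bf 2.} The birth of a front is studied in \cite{N,YZ}. We give a direct argument, which shows the dependence on $\omega$. Near $\xi=0$ the graph of the datum can be written as $\xi=Y_0(y',u)$. The characteristics carry it to
$$\xi~=~Y(t,y',u)~\doteq~Y_0\bigl(y'-tG'(u),u\bigr)+tq'(u).$$
For $\omega=0$, at the birth we have $Y_u=Y_{uu}=0$, $Y_{uuu}>0$, $Y_{ut}<0$. Write the two states of the shock as $w\pm k$. The equation
$$\frac{Y(t,y',w+k)-Y(t,y',w-k)}{2k}~=~0$$
defines a smooth function $t=\tau(w,k,y')$, even in $k$. For $t=\tau$, Taylor's formula gives
$$Y_u(\tau,y',w\pm k)=\pm kH^\pm,\qquad H^\pm=H(w,\pm k,y'),\qquad
H=Y_{uu}(\tau,y',w)+\frac k3\,Y_{uuu}(\tau,y',w)+O(k^2).$$
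Let $[\cdot]$ denote the jump between the two states. Along a trajectory one must have $d\xi/dt=[q]/[u]$ and $dy'/dt=[G]/[u]$. Since $Y_t=q'-G'\cdot\nabla_{y'}Y$, for $u=w\pm k$ this means
$$Y_u\,\frac{du}{dt}~=~\frac{[q]}{[u]}-q'(u)-\Bigl(\frac{[G]}{[u]}-G'(u)\Bigr)\cdot\nabla_{y'}Y~=~\pm kE^\pm .$$
Here $E^\pm=E(w,\pm k,y')$, where $E$ is smooth and close to $-q''>0$. Multiplying the vector field by $-H^+H^-$, we obtain the smooth system
\begin{equation}\label{ode}
\dot w\pm\dot k~=~-E^\pm H^\mp,\qquad\qquad \dot y'~=~-H^+H^-\,[G]/[u].
\end{equation}
The set $\{k=0,\,Y_{uu}=0\}$ is a graph over $y'$ and consists of equilibria. The two transversal eigenvalues are $-EY_{uuu}<0$ in the $w$ direction and $EY_{uuu}/3>0$ in the $k$ direction. A normally hyperbolic manifold of equilibria has a unique local unstable manifold, which is smooth and depends continuously on the vector field, together with all derivatives \cite{F}. (For large $|y'|$ the system is the unperturbed one, so there is no lack of compactness.) This manifold is a graph $w=w(k,y')$. It is even in $k$, by the symmetry of (\ref{ode}).

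On the unstable manifold, $t=\tau$ and $\xi=Y(\tau,y',w+k)$ are even in $k$, hence smooth functions of $(k^2,y')$. Moreover, $\partial t/\partial(k^2)=-Y_{uuu}/(6Y_{ut})>0$ at $k=0$. We thus get a smooth front $\xi=\phi(t,y')$, $t\geq t_0(y')$, which is a union of trajectories and converges to the planar one as $\omega\to0$. Since $Y_u$ is strictly convex in $u$ and decreasing in $t$, it is positive for $t<t_0(y')$, and also outside $]w-k,w+k[$ for $t>t_0(y')$. Inverting $Y$ on these branches gives a weak solution. Its jump is admissible because $q-\nabla_{y'}\phi\cdot G$ is strictly concave. This settles the case $q''<0$.

{\bf 3.} Suppose that $(a,c)$ and $(c,b)$ are attainable and $(a,b)$ is admissible. Place the two profiles so far apart that both shocks form before they interact. The left shock has speed $>q'(c)$ and the right one has speed $<q'(c)$. Hence they meet transversally. The trajectories of $P(u^b)-P(u^a)$ issuing from the intersection form the merged front. Therefore $(a,b)$ is attainable.

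{\bf 4.} Let $(a,b)$ be attainable and let $0\le a-a'\le\beta$, $0\le b'-b\le\beta$. Add to the profile a ramp from $a'$ to $a$ on $[-2L,-L]$ and a ramp from $b$ to $b'$ on $[L,2L]$, with slopes at most $2\beta/L$. For $L$ large, the shock forms before it meets the ramps. The ramps evolve smoothly for a time at least $L/(C\beta)$. If $\beta$ is small, the shock stays uniformly strictly admissible, and hence absorbs both ramps within time $CL$. For small $\omega$ the same is true of the perturbed front, by smooth dependence of its trajectories.

Hence $(a',b')$ is attainable for small $\beta$. The bound on $\beta$ is uniform for $(a,b)$ in a compact set of admissible pairs. It follows that attainability propagates along every continuous, increasing family of intervals whose endpoints form admissible pairs.

{\bf 5.} Consider now any admissible pair. By Sard's theorem and step 4, we can assume that its speed is a regular value of $q'$. Subtracting a linear function, $q(a)=q(b)$ and $q$ is a Morse function on $[a,b]$. We use induction on the number of its local maxima.

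If there is only one, the intervals $\{q\geq {\rm const}\}$ connect $[a,b]$ with a small interval where $q''<0$, and we are done. Otherwise, let $c$ be a lowest interior local minimum. For $q(a)\le l<q(c)$, the set $\{u\in[a,b]\,;~q(u)\ge l\}$ is an interval $[a_l,b_l]$, and $(a_l,b_l)$ is admissible. For $l$ close to $q(c)$, the pairs $(a_l,c)$ and $(c,b_l)$ are admissible too. Their speeds are close to zero, hence are regular values of $q'$, and each has fewer local maxima. By induction they are attainable. Steps 3 and 4 conclude the proof.
\endproof

The next lemma concentrates this process in a thin layer. It also shows how to create one edge.

\begin{lemma}\label{l:edge}
Let $(a,b)$ be admissible with $q(a)=q(b)$, and let $R,\gamma,t_1>0$. There is a smooth function $\bar u$ with values in $[a,b]$, equal to $a$ for $\xi\le-\gamma$ and to $b$ for $\xi\geq\gamma$, such that the following holds for small $\omega$. At time $t_1$ and for $|y'|\le R$, the solution with datum $\bar u+\omega$ consists of the streams $u^a,u^b$, separated by a graph $\xi=\phi(y')$ with $\|\phi\|_{W^{1,\infty}}\le\gamma$. Moreover:
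\begin{itemize}
\item[(i)] One can choose $\bar u$ so that $\phi$ is smooth.
\item[(ii)] Assume that $q''(b)<0$, and that $\nu\cdot G$ is not a linear combination of $1,u,q$ on any left neighborhood of $b$. Given a hyperplane $\{\nu\cdot y'={\rm const}\}$, one can instead choose $\bar u$ so that $\phi$ is the maximum or the minimum of two smooth functions, with an edge along a smooth hypersurface $\gamma$-close to this hyperplane in $\C^1$.
\end{itemize}
\end{lemma}

{\bf Proof.} {\bf 1.} For (i), take $\bar u=\Theta(\xi/\lambda)$ with $\lambda>0$ small.

{\bf 2.} For (ii), choose $a=a_0<a_1<a_2<a_3=b$, with $a_1$ so close to $b$ that all six pairs are admissible. By assumption, $a_2$ can be chosen so that the four points $(a_i,q(a_i),\nu\cdot G(a_i))$ are not coplanar. Call $\sigma_1>\sigma_2>\sigma_3$ the speeds of the pairs $(a_{i-1},a_i)$, and set $\sigma'=\nu\cdot(G(a_3)-G(a_2))/(a_3-a_2)$. Consider the three planar shocks
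$$\xi=\sigma_1(t-t_*),\qquad \xi=\sigma_2(t-t_*),\qquad
\xi=\sigma_3(t-t_*)+\beta\bigl(\nu\cdot(y'-y_0')-\sigma'(t-t_*)\bigr),$$
where $0<\beta\ll t_*\ll\min\{\gamma,t_1\}$. On a given bounded set of $y'$ they are disjoint at $t=0$, and have merged by time $2t_*$. On one side of the hyperplane $\nu\cdot(y'-y_0')=0$ the first two merge first. On the other side the last two merge first. The final front thus lies in two planes, both close to $\{\xi=0\}$ and both containing the triple intersection.

We claim that these planes are distinct. Let $N_i$ be the normals of the three shocks and $\Delta_j=P(a_j)-P(a_{j-1})$. Suppose the two planes have a common normal $\sum c_iN_i$. Here $c_i>0$, because the normal of a merged shock is a positive combination of the two incoming normals. Set $M_{ij}=c_iN_i\cdot\Delta_j$. The Rankine-Hugoniot conditions for all the shocks involved give
$$M_{ii}=0,\qquad M_{12}+M_{21}=0,\qquad M_{23}+M_{32}=0,\qquad \sum_{i,j}M_{ij}=0.$$
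Hence $M$ is a skew-symmetric $3\times3$ matrix, and is singular. But the $N_i$ span the same space as $dt,\,d\xi,\,\nu\cdot dy'$. So the four points chosen above would be coplanar, a contradiction.

{\bf 3.} Produce each of the three shocks from a very thin profile, using Lemma~\ref{l:att}. For small $\omega$ the three fronts are smooth and close to the planes. All the intersections in step 2 are transversal, and persist. The final front consists of two smooth graphs with different gradients, joined along the trajectories through the triple intersection. The position of this edge at time $t_1$ is adjusted by the choice of $y'_0$.
\endproof

\section{Shock patterns containing closed loops}
\label{s:4}

\subsection{Two patterns of planes.}

Pattern {\bf A} involves the five states
$$v_1=-4,\quad v_2=-\tfrac34,\quad v_3=0,\quad v_4=\tfrac34,\quad v_5=10,\qquad\quad
(f_i,g_i)\doteq(-v_i^4,\ v_i^2-v_i^3).$$
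Pattern {\bf B} involves one more state, whose index $m$ is ordered between 3 and 4:
$$v_m=\tfrac38,\qquad\quad (f_m,g_m)\doteq\bigl(-\tfrac{45}{256},\ \tfrac9{128}\bigr).$$
In $\R^3$ with coordinates $(x,y,r)$, set $\Psi_i=g_ix-f_iy$ for $i\neq2$, and $\Psi_2=g_2x-f_2y+r$. The {\it face} $e=ij$ between two states $v_i<v_j$ will lie in the plane $\Psi_i=\Psi_j$, that is
\begin{equation}\label{plane}
x~=~s_e\,y+k_e\,r,\qquad\qquad s_e=\frac{f_j-f_i}{g_j-g_i}\,.
\end{equation}
Here $k_e=1/(g_l-g_2)$ if $e$ joins the states $2$ and $l$, and $k_e=0$ otherwise. We set $N_e=(1,-s_e,-k_e)$. In increasing order, the slopes are (decimals are truncated)
$$\begin{array}{c|ccccccccccc}
e&12&13&3m&34&m4&23&2m&24&15&25&45\\ \hline
s_e\rule{0pt}{13pt}&-3.235&-\frac{16}5&-\frac52&-\frac94&-2&-\frac9{28}&-\frac2{13}&0&9.942&11.098&11.109
\end{array}$$

To describe a pattern, we list the states met on a line $(y,r)={\rm const}$ as $x$ increases. Consecutive states are separated by the plane (\ref{plane}). As $y$ increases, the list changes as follows. The number over an arrow is the value of $y/|r|$ where the change occurs.
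\begin{equation}\label{lists}
\begin{array}{ll}
{\bf A},\ r>0:& (15)\xrightarrow{\ 0\ }(1345)\xrightarrow{0.352}(12345)\xrightarrow{0.526}(1245),\\[2mm]
{\bf B},\ r>0:& (15)\xrightarrow{\ 0\ }(13m45)\xrightarrow{0.352}(123m45)\xrightarrow{0.466}(12m45)\xrightarrow{0.592}(1245),\\[2mm]
{\bf A},{\bf B},\ r<0:\quad& (15)\xrightarrow{-0.0009}(125)\xrightarrow{0.106}(1245).
\end{array}
\end{equation}
Each arrow is a {\it junction}: a half line where the functions $\Psi_i$ of all the states involved coincide. We orient the face $ij$ toward increasing $y$ if $g_j>g_i$, which happens for $34$, $3m$, $m4$. All the other faces are oriented toward decreasing $y$. Every junction then has two incoming faces:
\begin{equation}\label{junc}
\begin{array}{llll}
{\bf A},\ r>0:& 13+45\to15,\,34;& 34+24\to23;& 23+12\to13;\\[1mm]
{\bf B},\ r>0:& 13+45\to15,\,3m,\,m4;\ & m4+24\to2m;\ \ 3m+2m\to23;\ & 23+12\to13;\\[1mm]
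r<0:& 24+45\to25;& 25+12\to15.
\end{array}
\end{equation}
Two facts can be read from the table of slopes.
\begin{itemize}
\item[{\bf (P1)}] At each junction, every outgoing slope lies strictly between the two incoming slopes.
\item[{\bf (P2)}] In each list, two consecutive faces either diverge as $y$ increases, or converge and meet at the next junction.
\end{itemize}
The faces $12$, $24$, $45$ come from infinity, and will be called {\it external}. Their normals are linearly independent. The face $15$ goes out to infinity. Pattern {\bf A} contains the loop $13\to34\to23\to13$. Pattern {\bf B} contains the two loops
\begin{equation}\label{loops}
13\to3m\to23\to13,\qquad\qquad 13\to m4\to2m\to23\to13.
\end{equation}
Each of the states $3$ and $m$ occupies a cone over a triangle, contained in $\{r>0\}$.

\subsection{The flux functions.}

Set $I=[-5,11]$. Given a smooth curve $p=(p_x,p_y,p_r):I\to\R^3$, write $q_e=N_e\cdot p$. Our basic example is
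\begin{equation}\label{quartic}
p^\circ(u)~\doteq~(-u^4,\ u^2-u^3,\ 0).
\end{equation}
We consider the following assumptions.
\begin{itemize}
\item[{\bf (A1)}] {\it One has $p(v_i)=(f_i,g_i,0)$, and for every face $e=ij$ the function $q_e$ satisfies (\ref{sa}) on $[v_i,v_j]$, with one exception. For pattern {\bf A} we require that $p_r\equiv0$ and that $p=p^\circ$ near $v_3=0$, so that $q_e'(0)=0<q_e''(0)$ for $e=13,23,34$.}
\item[{\bf (A2)}] {\it Near $v_4$ one has $p=p^\circ$ for pattern {\bf A}, and $p=p^\circ+(0,0,(u-v_4)^5)$ for pattern {\bf B}.}
\item[{\bf (A3)}] {\it There is $v_6\in\,]v_4,v_5[$ such that $q_{15}''>0$ on $\{v_1\}\cup[v_6,v_5]$, and the tangent line to $q_{15}$ at $v_1$ lies strictly below $q_{15}$ on $]v_1,v_6]$. Moreover $q_{15}'(v_5)<-5c$, where $c\doteq1+\max_I|(p_y',p_r')|$.}
\end{itemize}
The last one is needed only for Theorem~\ref{t:2}.

\begin{lemma}\label{l:flux}
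The curve $p^\circ$ satisfies {\bf (A1)--(A2)} for pattern {\bf A}. For each of the two patterns there exists a curve satisfying {\bf (A1)--(A3)}.
\end{lemma}

{\bf Proof.} {\bf 1.} For $p=p^\circ$ and $s=s_e$ we have $q_e'(u)=-u\,(4u^2-3su+2s)$. The case $s=0$ is clear. If $s<0$, the critical points of $q_e$ are a nondegenerate minimum at $0$ and one nondegenerate maximum on each side. This settles the faces $12,13,23,34$, whose intervals lie on one side of $0$.

For $e=15,25,45$ we have $s>9$. The critical points are then a maximum at $0$, a minimum at some $u_*\in\,]0,v_4[\,$, and a maximum beyond $v_4$. This settles $e=45$. Since $u^2-u^3\le 4/27<g_2$ on $[0,1]$, we also have $q_e(u_*)>q_e(v_2)>q_e(v_1)$. This settles $e=15,25$.

{\bf 2.} For both patterns, the prescribed values $p(v_i)$ satisfy
\begin{equation}\label{inter}
q_{ij}(v_l)~>~q_{ij}(v_i)\qquad\hbox{whenever}\quad v_i<v_l<v_j.
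\end{equation}
If $m$ is not involved, this follows from step 1. For $l=m$ and $ij=24,25,15$, the inequalities $f_m>f_2$, $g_m<g_2$, $s_{ij}\geq0$ give $q_{ij}(v_m)>q_{ij}(v_2)\geq q_{ij}(v_i)$. Finally, $q_{2m}(v_3)=0>q_{2m}(v_m)$.

{\bf 3.} We now prescribe $p$ near each state. Near $v_2$ take $p=p^\circ$, and near $v_4$ follow {\bf (A2)}. For pattern {\bf A} take $p=p^\circ$ near $v_3$. For pattern {\bf B} and $i=3,m$, take $p$ affine near $v_i$, with $-p'(v_i)$ in the interior of the cone occupied by the state $i$. Near $v_1$ and $v_5$ take respectively
$$\bigl(f_1+s_{15}(u-v_1)+(u-v_1)^2,\ \ g_1+u-v_1,\ \ 0\bigr),\qquad
\bigl(f_5-M(u-v_5)+(u-v_5)^2,\ \ g_5,\ \ 0\bigr).$$
Extend $p_y,p_r$ smoothly to $I$, with $p_r\equiv0$ for pattern {\bf A}. Then choose $M>5c$ and extend $p_x$.

Notice that $q_e'(v_2)=(27+51s_e)/16$ and $q_e'(v_4)=(3s_e-27)/16$. Together with (\ref{inter}), this shows that all inequalities in {\bf (A1)} hold near the states, except that $q_{15}'(v_1)=0<q_{15}''(v_1)$. Adding to $p_x$ a large nonnegative function which vanishes near the states, we obtain $q_{ij}>q_{ij}(v_i)$ on each interval $]v_i,v_j[\,$. Fix $v_6$ close to $v_5$. Finally, add to $p_x$ a small positive multiple of a function which equals $u-v_1$ near $v_1$ and is supported near $v_1$. Then {\bf (A1)--(A3)} hold.
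\endproof

From now on, $p$ satisfies {\bf (A1)--(A2)}. We use space-time coordinates
$$X=(x,y,z),\qquad z=(r,z')\in\R^{d-1},$$
and regard $p$ as a curve in the subspace $\{z'=0\}$. Let $\ve>0$ be small.

{\bf Case A} ($d\geq2$). The time is $t=1-r$. Choose a vector $\bfw\in\R^3$ with $r$-component $-1$, such that $-\bfw$ lies inside the cone of the state 3. Define
\begin{equation}\label{PA}
P(u)~=~p(u)+\ve u\,\bfw .
\end{equation}

{\bf Case B} ($d\geq3$). Here $z=(r,t,z'')$, and $r$ is a space variable. Choose a smooth function $h$ with $h(v_4)=v_4+1$ and $h(v_i)=v_i$ for the other states. Define
\begin{equation}\label{PB}
P(u)~=~p(u)+\ve h(u)\,\bfe_r+\ve u\,\bfe_t\,.
\end{equation}

In both cases the time component of $P$ is $\ve u$, so $\div_XP(u)=0$ is an equation of the form (\ref{CL}). We also allow arbitrary smooth perturbations of the spatial components of $P$, whose norm in $\C^5(I)$ is sufficiently small compared with $\ve$. This gives an open set of fluxes.

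\section{Interaction of shock fronts}
\label{s:5}

Write $u_i=u^{v_i}$ for the streams, which we need for $0\le t\le3$. Outside this time interval we cut off $u_i-v_i$, so that it has compact support in $\R^{1+d}$. Set $\delta=\max_i\|u_i-v_i\|_{\C^2}$.

Three small parameters will be chosen, in this order: $\ve$, then a parameter $\gamma$ that measures the perturbation of the fronts, and finally the size of $\omega$. In particular $\delta\ll\gamma$. We denote by $\eta$ any quantity that can be made arbitrarily small by these choices. Constants $C$ and symbols $O(\cdot)$ do not depend on $\gamma$ or $\omega$.

\subsection{A single junction.}

The trajectories of the face $e=ij$ are the integral curves of
$$Z_e~\doteq~\frac{P(u_j)-P(u_i)}{P_y(u_j)-P_y(u_i)}\,.$$
This field is constant for $\omega=0$, and is close to $(s_e,1,0)$. Call $(\xi_e(X),0,\zeta_e(X))$ the point where the integral curve through $X$ crosses $\{y=0\}$. We refer to $\zeta_e(X)\in\R^{d-1}$ as the {\it label} of the trajectory. For every Lipschitz function $\vp$ of the label, the hypersurface
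$$\Sigma_e[\vp]~\doteq~\bigl\{X\,;~\xi_e(X)=\vp(\zeta_e(X))\bigr\}$$
satisfies the Rankine-Hugoniot condition. All label functions will have Lipschitz constant less than 3. We write $S(\vp)\in[0,\infty]$ for the smallest $S\geq 0$ such that $\vp+S|z|^2/2$ is convex. A bar denotes the object corresponding to $\omega=0$.

Let $e,e'$ be the incoming faces at one of the junctions (\ref{junc}), and let $e''$ be an outgoing face. By {\bf (P1)} we have $s_{e''}=\theta s_e+\theta's_{e'}$, with $\theta,\theta'>0$ and $\theta+\theta'=1$.

\begin{lemma}\label{l:J}
For each label $z$ there is exactly one point $X\in\Sigma_e[\vp]\cap\Sigma_{e'}[\vp']$ with $\zeta_{e''}(X)=z$. Define the outgoing function $\psi=\J(\vp,\vp')$ and the two {\rm parents} of $z$ by
$$\psi(z)=\xi_{e''}(X),\qquad b(z)=\zeta_e(X),\qquad b'(z)=\zeta_{e'}(X).$$
Then $b,b'$ differ from the identity by maps with Lipschitz constant $\eta$. Moreover:
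\begin{itemize}
\item[(i)] If $\tilde\psi=\J(\tilde\vp,\tilde\vp')$, then for each $z$ there are $\mu,\mu'$ within $\eta$ of $\theta,\theta'$ such that
$$(\tilde\psi-\psi)(z)~=~\mu\,(\tilde\vp-\vp)(b(z))+\mu'\,(\tilde\vp'-\vp')(b'(z)).$$
\item[(ii)] One has $\|\J(\vp,\vp')-\bar\J(\vp,\vp')\|_\infty\le C\delta$. If $\ell,\ell'$ are linear, then so is $\ell''=\bar\J(\ell,\ell')$, and
$$\Lip(\psi-\ell'')~\le~(\theta+\eta)\,\Lip(\vp-\ell)+(\theta'+\eta)\,\Lip(\vp'-\ell')+C\delta.$$
The maps $b,b'$ differ in $W^{1,\infty}$ from the linear parent maps of $\bar\J(\ell,\ell')$ by at most $C(\delta+\|\vp-\ell\|_{W^{1,\infty}}+\|\vp'-\ell'\|_{W^{1,\infty}})$.
\item[(iii)] $S(\psi)\le(\theta+\eta)S(\vp)+(\theta'+\eta)S(\vp')+C$.
\item[(iv)] If $\vp,\vp'$ are semiconvex and $\psi$ is differentiable at $z$, then $\vp$ is differentiable at $b(z)$ and $\vp'$ at $b'(z)$.
\item[(v)] If $\vp'$ is smooth near $b'(z)$, then the graph of $\psi$ near $z$ is the image of the graph of $\vp$ near $b(z)$ under a smooth local diffeomorphism.
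\end{itemize}
The analogues of (iii)--(iv) hold for semiconcave functions.
\end{lemma}

{\bf Proof.} {\bf 1.} Use $(\xi,y,z)=(\xi_{e''},y,\zeta_{e''})$ as coordinates. Up to errors with Lipschitz constant $\eta$, we have $\xi_e=\xi+(s_{e''}-s_e)y$ and $\zeta_e=z$. These functions differ by $O(\delta)$ in $\C^2$ from the linear functions $\bar\xi_e,\bar\zeta_e$. The same holds for $e'$. We must solve
$$A\doteq\xi_e-\vp(\zeta_e)=0,\qquad\qquad A'\doteq\xi_{e'}-\vp'(\zeta_{e'})=0$$
for $(\xi,y)$. Without the errors this is an invertible linear system, and $\xi=\theta\vp(z)+\theta'\vp'(z)$. The contraction principle gives a unique solution $(\xi(z),y(z))$, which is Lipschitz. It also gives the first claim on $b,b'$ and the sup norm bounds in (ii). To prove the remaining estimates we can assume, by approximation, that $\vp,\vp'$ are smooth.

{\bf 2.} Define $\mu,\mu'$ by $\mu A_\xi+\mu'A'_\xi=1$ and $\mu A_y+\mu'A'_y=0$. They are within $\eta$ of $\theta,\theta'$. If constants are added to $\vp,\vp'$, the derivatives of $\psi(z)$ with respect to these constants are $\mu,\mu'$. Now subtract from $\tilde\vp$ and $\tilde\vp'$ the constants $(\tilde\vp-\vp)(b(z))$ and $(\tilde\vp'-\vp')(b'(z))$. The new surfaces pass through $X$, so their outgoing function equals $\psi(z)$ at $z$. Restoring the constants, we obtain (i).

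{\bf 3.} The gradient $\nabla\psi$ is a smooth function of $\nabla\vp(b)$, $\nabla\vp'(b')$, and the first derivatives of $\xi_e,\zeta_e,\xi_{e'},\zeta_{e'}$. The same is true of $Db$ and $Db'$. Without the errors of step 1, $\nabla\psi=\theta\nabla\vp+\theta'\nabla\vp'$. The mean value theorem now yields (ii).

Differentiating the two equations twice along $X(z)=(\xi(z),y(z),z)$, we find
$$D^2\psi~=~-DX^T(\mu D^2A+\mu'D^2A')DX~=~\mu\,Db^TD^2\vp\,Db+\mu'\,(Db')^TD^2\vp'\,Db'+O(\delta).$$
This proves (iii).

{\bf 4.} To prove (iv), take any subgradients $\pi$ of $\vp$ at $b(z)$ and $\pi'$ of $\vp'$ at $b'(z)$. There are functions $\tilde\vp\le\vp$ and $\tilde\vp'\le\vp'$ which touch $\vp,\vp'$ at these points, and are smooth nearby with gradients $\pi,\pi'$. By (i), the locally smooth function $\tilde\psi$ touches $\psi$ from below at $z$. Hence $\nabla\tilde\psi(z)=\nabla\psi(z)$, and at the point $X$
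$$d\xi_{e''}-\nabla\psi(z)\cdot d\zeta_{e''}~=~\mu\,(d\xi_e-\pi\cdot d\zeta_e)+\mu'\,(d\xi_{e'}-\pi'\cdot d\zeta_{e'}),\qquad \mu,\mu'>0.$$
Apply both sides to $Z_e$. The first bracket vanishes, and the second is close to $s_e-s_{e'}\neq0$. Hence $\mu'$ does not depend on $\pi$. The identity then determines $\mu$ and $\pi$. A semiconvex function with a unique subgradient at a point is differentiable there. The argument for $\vp'$ is the same.

Finally, (v) holds because $Z_e$ and $Z_{e''}$ are both transversal to the smooth hypersurface $\Sigma_{e'}[\vp']$.
\endproof

\subsection{The conical solution.}

Let functions $\vp_{12},\vp_{24},\vp_{45}$ be given for the external faces, together with a function $K$ for the face $13$. Applying $\J$ at the junctions (\ref{junc}), in the order written, we obtain functions $\vp_e$ for the other faces, and a new function $\RR K$ for the face $13$. The face $15$ receives two functions, one from the junction with $r>0$ and one from the junction with $r<0$.

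At the junction $23+12\to13$ the external face has a fixed positive weight. Hence, when the estimates (i)--(iii) of Lemma~\ref{l:J} are composed, the total coefficient of $K$ is at most some $\kappa<1$. In particular, $\RR$ is a contraction in the sup norm.

Take $\omega=0$ and $\vp_e=k_er$ for the external faces. Then $\RR$ is a contraction also on the multiples of $r$. Its fixed point yields linear functions $\ell_e=\bar k_er$, with $\bar k_e\to k_e$ as $\ve\to0$. For small $\ve$ the hyperplanes $\bar\Sigma_e[\ell_e]$ are arranged as in (\ref{lists}). The face $15$ consists of two planar pieces, joined along the trajectories whose label has $r=0$. Call $U$ the resulting function with values $v_i$. It is nondecreasing in $x$.

All jumps of $U$ are strictly admissible. Indeed, their normals $\bar N_e$ converge to $N_e$ as $\ve\to0$, so this follows from {\bf (A1)} except near $u=0$ in case {\bf A}. There $\bar N_e\cdot P$ is strictly convex, and its derivative at $0$ has the sign of $N_e\cdot\bfw$. By the choice of $\bfw$, this sign is negative for $e=13,23$ and positive for $e=34$, as required. Thus $U$ is an entropy solution, and time increases along the orientation of each face.

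Composing the parent maps around a loop, we obtain a {\it backward map} $B$ on the labels of the face $13$. For $U$ this is a linear map $\bar B$ which fixes $\{r=0\}$. We compute it to first order in $\ve$. In (\ref{lists}), a face $ij$ of a loop covers a $y$-interval of length $L_{ij}|g_j-g_i|\,r$, for some $L_{ij}>0$. Along this face, $t$ increases by $\ve(v_j-v_i)L_{ij}r$, to first order.

In case {\bf A}, $r$ decreases by the same amount. Therefore
\begin{equation}\label{BA}
\bar B^{-1}(r,z')~=~(\lambda r,\ z'+r\,{\bf c})\qquad\hbox{for some }~0<\lambda<1,\quad{\bf c}\in\R^{d-2}.
\end{equation}
In case {\bf B}, $r$ increases by $\ve(h(v_j)-h(v_i))L_{ij}r$. This equals the increase of $t$, except on the face $m4$, where it is larger. Hence the two loops (\ref{loops}) give
\begin{equation}\label{BB}
\bar B_j(r,t,z'')~=~\bigl(\rho_jr,\ \ t-c_j(1-\rho_j)r,\ \ z''+r\,{\bf c}_j\bigr),\qquad \tfrac23<\rho_j<1,\quad c_1>c_2 .
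\end{equation}
Indeed, as $\ve\to0$ we have $\rho_j\to1$ and $c_1\to1$, while $c_2$ has a limit less than $1$.

For an external face $e$, let $G_e$ be the open set of labels whose trajectory in $U$ reaches its junction at a positive time. In case {\bf A}, let $G_{13}$ be the open set of labels of the face $13$ whose trajectory starts at a negative time and ends at a positive time. All these trajectories cross $\{t=0\}$ at an interior point of their face.

\subsection{Perturbed solutions.}

In case {\bf A}, fix a smooth function $0\le\chi\le1$ with compact support in $G_{13}$. In case {\bf B}, set $\chi\equiv0$.

\begin{proposition}\label{p:pert}
Let $\vp_{12},\vp_{24},\vp_{45},\vp^*$ differ from $\ell_{12},\ell_{24},\ell_{45},\ell_{13}$ by $O(\gamma)$ in $W^{1,\infty}$. Then the equation
\begin{equation}\label{fix}
K~=~\chi\,\vp^*+(1-\chi)\,\RR K
\end{equation}
has a unique solution $K=\vp_{13}$ with $K-\ell_{13}$ bounded. All functions $\vp_e$ and all parent maps differ from those of $U$ by $O(\gamma)$ in $W^{1,\infty}$. For $0\le t\le3$ the hypersurfaces $\Sigma_e[\vp_e]$ are arranged as in (\ref{lists}). The function which equals $u_i$ in the region of the state $i$ is an entropy solution.
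\end{proposition}

{\bf Proof.} {\bf 1.} Iterate (\ref{fix}), starting from $\ell_{13}$. By Lemma~\ref{l:J} the iterates $K_n$ satisfy
$$\|K_{n+1}-\ell_{13}\|_\infty\le\kappa\|K_n-\ell_{13}\|_\infty+C\gamma,$$
$$\Lip(K_{n+1}-\ell_{13})\le\kappa\,\Lip(K_n-\ell_{13})+C\|K_n-\ell_{13}\|_\infty+C\gamma .$$
They thus remain $O(\gamma)$-close to $\ell_{13}$ in $W^{1,\infty}$, and converge uniformly to the unique solution. The other bounds follow from Lemma~\ref{l:J}.

{\bf 2.} The three external hypersurfaces meet along a set $V$, which is a graph over the variables $z'$, of size $O(\gamma)$ in $W^{1,\infty}$. Let $X\in V$. If $X\in\Sigma_{13}[K]$, then every outgoing hypersurface contains $X$, including $\Sigma_{13}[\RR K]$. Moreover $\chi(\zeta_{13}(X))=0$. Starting the iteration from a translate of $\ell_{13}$ through $X$, we conclude that all the $\Sigma_e[\vp_e]$ contain $V$.

In particular, the two functions for the face $15$ agree on the hypersurface $\zeta_{15}(V)$. We define $\vp_{15}$ by using the first one on the side of larger $r$, and the second one on the other side.

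{\bf 3.} Fix $z$ with $0\le t\le3$. In this slice each hypersurface is a graph $x=\Phi_e(y)$, with slopes within $\eta$ of $s_e$. At each junction the two incoming graphs cross at exactly one point, and the outgoing graphs pass through it. For the face $13$ this is true because $\chi$ vanishes on the labels that leave the junction at times $t\geq0$.

The $y$-coordinates of the junctions differ from the linear functions of $r$ in (\ref{lists}) by functions of $z$ with Lipschitz constant $\eta$. They all coincide on the projection of $V$ to the $z$-space. Hence, on each side of this projection, they are ordered as in (\ref{lists}). We use the corresponding row of (\ref{lists}) to assign the states. The label $\zeta_{15}$ of a junction point is a homeomorphic function of $z$, close to the identity, which maps the projection of $V$ to $\zeta_{15}(V)$. This assignment is therefore consistent with the definition of $\vp_{15}$.

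It remains to see that the graphs in each list are ordered. Proceed in the direction of increasing $y$. At the start of each interval they are weakly ordered, because the new ones begin at the junction point. By {\bf (P2)}, two consecutive graphs either diverge, or meet exactly at the end of the interval.

{\bf 4.} The jumps of the resulting function lie on the $\Sigma_e[\vp_e]$, and satisfy the Rankine-Hugoniot condition. Their states and normals are $O(\gamma)$-close to those of $U$. Hence they are strictly admissible.
\endproof

By step 2, each backward map fixes every point of the graph $\zeta_{13}(V)=\{r=r_V(z')\}$. Let us use $\hat r=r-r_V(z')$ as a coordinate in place of $r$, and let $\bar B$ act by the same formulas in the new coordinates. Then
\begin{equation}\label{Best}
\Lip(B-\bar B)\le C\gamma,\qquad\qquad |B(z)-\bar B(z)|\le C\gamma\,|\hat r| .
\end{equation}
The same holds for $B^{-1}$. It also holds after a further change of the coordinates $z'$ which is $O(\gamma)$-close to the identity in $W^{1,\infty}$.

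\section{Smooth initial data}
\label{s:6}

When $U(0,\cdot)$ is smoothed, we do not know the exact solution near the junctions. We shall instead trap it between two of the solutions of Proposition~\ref{p:pert}, which coincide on the trajectories of interest.

Let $e$ range over $12,24,45$, and also $13$ in case {\bf A}. Fix compact sets $W_e\subset G_e$, which we call {\it windows}. Fix also a hyperplane $\Pi$ of labels, whose equation involves only $r$ in case {\bf A}, and only $r,t$ in case {\bf B}.

\begin{proposition}\label{p:bar}
For every small $\gamma>0$ there is a bounded smooth function $\bar u_0$ such that, for all small $\omega$, the solution with datum $\bar u_0+\omega$ satisfies
\begin{equation}\label{sand}
u^-~\le~u~\le~u^+\qquad\quad\hbox{for}\quad \gamma\le t\le3.
\end{equation}
Here $u^\pm$ are given by Proposition~\ref{p:pert}, and their label functions $\vp^\pm_e$ have the following properties.
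\begin{itemize}
\item[(i)] $\vp_e^+=\vp_e^-$ on $W_e$.
\item[(ii)] These functions are smooth on $W_e$, except that $\vp_{24}^\pm$ has an edge along a smooth hypersurface which is $O(\gamma)$-close to $\Pi$ in $\C^1$.
\item[(iii)] $\vp^+_{12}$ and $\vp^+_{45}$ have bounded second derivatives, and $\vp_{24}^+$ is semiconvex or semiconcave.
\end{itemize}
\end{proposition}

{\bf Proof.} {\bf 1.} Choose smooth cutoffs $\chi_e$, equal to 1 on $W_e$ and compactly supported in $G_e$. The trajectories of $U$ with labels in the support of $\chi_e$ cross $\{t=0\}$ in a compact subset of the interior of the face $e$. Let $\N_e\subset\R^d$ be small neighborhoods of these subsets, independent of $\gamma$, whose closures are disjoint and meet no other face.

On a neighborhood of the closure of $\N_e$ we take the datum of Lemma~\ref{l:edge}, in coordinates where the face is $\{\xi=0\}$, with $t_1=\gamma$ and with $\gamma$ replaced by a small multiple of it. We use part (i) of that lemma for $e\ne24$. For $e=24$ we use part (ii), with the hyperplane corresponding to $\Pi$.

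Let us check the assumptions of part (ii). By {\bf (A2)} we have $q''(v_4)<0$. Apart from the time variable, the covectors $\nu$ and $\bar N_{24}$ involve only $x,y$ in case {\bf A}, and only $x,y,r$ in case {\bf B}. In these variables they are linearly independent. By {\bf (A2)}, the corresponding components of $P^{(k)}(v_4)$, $2\le k\le5$, span $\R^2$ and $\R^3$ respectively. Hence $\nu\cdot P$ is not a combination of $1,u,q$ near $v_4$.

Elsewhere we take a mollification of $U(0,\cdot)$, at a scale much smaller than $\gamma$. Gluing the pieces by a partition of unity, we obtain $\bar u_0$. By finite speed of propagation, on $\N_e$ the function $u(\gamma,\cdot)$ consists of two streams, separated by a front $\Sigma_e[\vp_e^*]$ with $\|\vp_e^*-\ell_e\|_{W^{1,\infty}}\le\gamma$.

{\bf 2.} For $a\in\R$, let $U_a$ be the function equal to $u_i(X)$ at the points where $U(X+a\bfe_x)=v_i$. It is nondecreasing in $a$, and $U_{-\gamma}\le\bar u_0+\omega\le U_\gamma$ at $t=0$. Apply Proposition~\ref{p:pert} with $\chi=0$ and with external functions $\ell_e\mp2\gamma$. By Lemma~\ref{l:J}, all the fronts obtained are within $O(\delta)$ of those of $U_{\pm2\gamma}$. The comparison principle yields
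\begin{equation}\label{rough}
U_{-3\gamma}~\le~u~\le~U_{3\gamma}\qquad\quad\hbox{for}\quad0\le t\le3.
\end{equation}

{\bf 3.} Define $u^\pm$ by Proposition~\ref{p:pert}, with $\chi=\chi_{13}$ and $\vp^*=\vp^*_{13}$ in case {\bf A}, and with external functions
$$\vp_e^\pm~=~\chi_e\,\vp_e^*+(1-\chi_e)(\ell_e\mp4\gamma).$$
Properties (i)--(iii) are clear. It remains to prove (\ref{sand}) at time $t=\gamma$.

Fix $\tau>0$ so that all trajectories of $U$ with labels in the supports of the $\chi_e$ end after time $\tau$. Keeping the same external functions and $\vp^*$, replace for a moment $\J$ by $\bar\J$. We compare the result with the translate of $U$ given by $\ell_e\mp4\gamma$, using Lemma~\ref{l:J}(i) with the parents of the latter. If a trajectory of $U$ starts at a time $\le\tau$, all its ancestors end at times $\le\tau$. Their labels thus lie outside the supports of the cutoffs. Since $\kappa<1$, the two constructions give the same outgoing function at such a label. Therefore, for $t\le\tau$, the fronts are those of the translate of $U$, except on the supports of the $\chi_e$. Returning to $\J$ moves all fronts by $O(\delta)$.

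Outside the sets $\N_e$, at time $\gamma$ we thus have $u^-\le U_{-3\gamma}$ and $U_{3\gamma}\le u^+$, and (\ref{rough}) applies. On $\N_e$, the function $\vp_e^\pm$ is a convex combination of $\vp_e^*$ and $\ell_e\mp4\gamma+O(\delta)$. Hence $\vp_e^+\le\vp_e^*\le\vp_e^-$, which again gives $u^-\le u\le u^+$.
\endproof

\section{Stable singularities}
\label{s:7}

\subsection{Shocks with infinitely many edges.}

\begin{theorem}\label{t:1}
Assume one of the following.
\begin{itemize}
\item[(a)] $d\geq3$, and the vectors $F''(\bar v),F'''(\bar v),F''''(\bar v)$ are linearly independent for some $\bar v\in\R$.
\item[(b)] $d=2$, and $F$ is sufficiently close in $\C^5([-5,11])$ to $(-u^4,\,u^2-u^3)$.
\end{itemize}
Then there are an open set of data $\U$, times $0<T_1<T_2$, and a bounded set $\Omega\subset\R^d$ with the following property. For every $u_0\in\U$ and $t\in[T_1,T_2]$, the points of $\Omega$ where $u(t,\cdot)$ has a shock with an edge form a set of infinite $(d-2)$-dimensional Hausdorff measure. In particular, for $d=2$ there are infinitely many corners.
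\end{theorem}

{\bf Proof.} {\bf 1.} In case (a), write $u=\bar v+\beta v$ and remove $F'(\bar v)$ by a Galilean transformation. After a linear change of the space variables, depending on $\beta$, the flux for $v$ converges in $\C^5(I)$ to $(v^2,v^3,v^4,0,\ldots,0)$ as $\beta\to0$. A further invertible linear change brings it as close as we like to $(-v^4,v^2-v^3,0,\ldots,0)$. In both cases, a rescaling of time and a Galilean transformation now lead to case {\bf A} with $p=p^\circ$.

{\bf 2.} Let $W_{13}\subset G_{13}$ be a closed ball with center $z_0=(r_0,0)$. In the solution $U$, follow the trajectories with these labels around the loop, infinitely many times. By (\ref{BA}), the external trajectories they meet have labels in a bounded set. These trajectories end at times bounded below by a positive constant. We can thus choose windows $W_{12},W_{24},W_{45}$ containing a fixed neighborhood of all those labels. Let $\Pi=\{r={\rm const}\}$ contain the label of the face $24$ met by $z_0$ during its first turn. Apply Proposition~\ref{p:bar}.

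{\bf 3.} Let $B$ be the backward map of $u^+$. Call $\Gamma_0$ the set of labels in $W_{13}$, with $z'$ in a small fixed ball, that meet the edge of the face $24$ during their first turn. This is a Lipschitz graph $\hat r=r_0+O(\gamma)$. Set $\Gamma_n=B^{-n}(\Gamma_0)$.

By (\ref{BA}) and (\ref{Best}), each application of $B^{-1}$ multiplies $\hat r$ by $\lambda+O(\gamma)$, and adds $({\bf c}+O(\gamma))\hat r$ to $z'$. Hence $\Gamma_n\cap\Gamma_0=\emptyset$ for $n\geq1$, so the sets $\Gamma_n$ are pairwise disjoint. Summing a geometric series, we also obtain
\begin{equation}\label{orbit}
|B^{-n}(z)-\bar B^{-n}(z)|~\le~C\gamma\qquad\quad\hbox{for all}~~z\in\Gamma_0,~~n\geq0.
\end{equation}
By Brouwer's theorem, the projection of each $\Gamma_n$ to the $z'$-space contains a ball of fixed radius. Therefore $\bigcup_n\Gamma_n$ has infinite $(d-2)$-dimensional measure.

{\bf 4.} Let $z\in\Gamma_0$. By (\ref{orbit}), all external labels met by its orbit lie in the interior of the windows. There the fronts of $u^+$ and $u^-$ coincide. They are smooth near these labels, with one exception: the edge of the face $24$ is met in the first turn. In later turns the label of that face has a smaller value of $r$.

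Since $\vp_{13}^+=\vp_{13}^-$ is smooth near $z$, Lemma~\ref{l:J}(v) and induction show that, for every $n\geq1$, the functions $\vp_{13}^\pm$ coincide near $B^{-n}(z)$ and have an edge there. At the junction $13+45\to15$ this edge is passed to the face $15$. Near the corresponding label, the functions $\vp^\pm_{15}$ coincide and have an edge.

These trajectories of the face $15$ start before time $1+O(\gamma)$. For $3/2\le t\le3$ they lie in the interior of that face, and in a fixed bounded set. By (\ref{sand}), near each of their points $u=u^+=u^-$. Labels and points of the front at time $t$ are in bi-Lipschitz correspondence. Step 3 thus completes the proof.
\endproof

\subsection{A shock which is nowhere smooth.}

We now turn to case {\bf B}. Here the two loops spread a single edge over a dense set.

\begin{lemma}\label{l:dense}
In case {\bf B}, one can choose the windows, the hyperplane $\Pi$, and a ball $W$ of labels contained in $\{r>0,\ t<3/2\}$, so that the following holds for small $\gamma$ and $\omega$. The functions $\vp_{15}^+,\vp_{15}^-$ of Proposition~\ref{p:bar} coincide on $W$, and are not differentiable at a dense set of points of $W$.
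\end{lemma}

{\bf Proof.} {\bf 1.} Let all three windows be the closed ball of radius $1/2$ about $z_*=(r,t,z'')=(0,1,0)$. With the notation of (\ref{BB}), set
$$a=\frac{c_1-c_2}2>0,\qquad\qquad \sigma=t-1-\frac{c_1+c_2}2\,r .$$
Going back from the face $13$ through $23$ and $2m$, each label $z$ has an ancestor $b_{24}(z)$ on the face $24$. Let $\Pi$ be the image of $\{\sigma=0\}$ under the linear map $\bar b_{24}$ of $U$. Apply Proposition~\ref{p:bar}. All parent maps below are those of $u^+$.

Near $z_*$, the labels $z$ such that $b_{24}(z)$ lies on the edge form a graph $\sigma=\sigma_0(r,z'')$, with $\|\sigma_0\|_{W^{1,\infty}}=O(\gamma)$. We use the coordinates $\hat r$, $\hat\sigma=\sigma-\sigma_0$, $z''$. By (\ref{BB}) and (\ref{Best}), up to errors $O(\gamma)|\hat r|$ with Lipschitz constant $O(\gamma)$,
\begin{equation}\label{Bj}
B_j(\hat r,\hat\sigma,z'')~=~\bigl(\rho_j\hat r,\ \ \hat\sigma+(-1)^ja(1-\rho_j)\hat r,\ \ z''+\hat r\,{\bf c}_j\bigr),\qquad j=1,2.
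\end{equation}

{\bf 2.} For a large constant $L$, the set
$$\Q~\doteq~\bigl\{L|\hat r|+|\hat\sigma|+|z''|<\beta\bigr\}$$
is mapped into itself by $B_1$ and $B_2$. Fix $\beta>0$ so small that all external labels met within one turn, forward or backward, by a label in $\Q$ lie in the windows. Lemma~\ref{l:J}(i) gives
$$\sup_\Q|\vp_{13}^+-\vp_{13}^-|~\le~\kappa\,\sup_\Q|\vp_{13}^+-\vp_{13}^-| .$$
Hence $\vp_{13}^+=\vp_{13}^-$ on $\Q$.

{\bf 3.} Suppose that $\vp_{24}^+$ is semiconvex; the other case is symmetric. By Lemma~\ref{l:J}(iii), the iterates converging to $K=\vp_{13}^+$ satisfy $S(K_{n+1})\le\kappa S(K_n)+{\rm const}$. Hence all the $\vp^+_e$ on the loops are semiconvex. By Lemma~\ref{l:J}(iv), for $z\in\Q$,
\begin{equation}\label{imp}
K\hbox{ is differentiable at }z\quad\Longrightarrow\quad \hat\sigma(z)\neq0,~\hbox{ and $K$ is differentiable at $B_1(z)$, $B_2(z)$.}
\end{equation}

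{\bf 4.} Consider the wedge $\OO=\{z\in\Q\,;~|\hat\sigma|<a\hat r/2\}$. Since $2/3<\rho_j<1$, formula (\ref{Bj}) shows that, for small $\gamma$,
$$B_1\bigl(\OO\cap\{\hat\sigma>0\}\bigr)\subset\OO,\qquad\qquad B_2\bigl(\OO\cap\{\hat\sigma<0\}\bigr)\subset\OO.$$
Suppose that $K$ is differentiable at every point of some ball $O_0\subset\OO$. We construct connected open sets $O_n\subset\OO$ on which $K$ is differentiable. Given $O_n$, by (\ref{imp}) the function $\hat\sigma$ has a constant sign on it. Set $O_{n+1}=B_{j_n}(O_n)$, where $j_n=1$ if this sign is positive and $j_n=2$ otherwise.

Let $\varrho_n=\rho_{j_0}\cdots\rho_{j_{n-1}}$. The map $B_j$ is bi-Lipschitz, with Jacobian $\rho_j+O(\gamma)$. On the other hand, $O_n$ lies in the part of the wedge where $\hat r\le C(1+C\gamma)^n\varrho_n$. Comparing volumes, we find
$$(1-C\gamma)^n\varrho_n\,|O_0|~\le~|O_n|~\le~C\,(1+C\gamma)^{2n}\varrho_n^2\,.$$
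Since $\varrho_n\le(\max_j\rho_j)^n$, for small $\gamma$ this fails as $n\to\infty$. Hence the points where $K$ is not differentiable are dense in $\OO$.

{\bf 5.} The wedge $\OO$ contains a ball independent of $\gamma$ and $\omega$. We can thus fix a ball $W$ of labels of the face $15$ whose parents lie in $\OO$ and in $W_{45}$. The conclusion follows from steps 2 and 4, by Lemma~\ref{l:J}(i) and (iv).
\endproof

\subsection{Solutions which are nowhere smooth.}

We can now prove the main result.

\begin{theorem}\label{t:2}
For every $d\geq2$ there is a nonempty set $\F_d$ of smooth fluxes, open for the norm of $\C^5([-5,11])$, such that each $F\in\F_d$ admits an open set of data $\U$ with the following property.
\begin{itemize}
\item[(i)] If $d\geq3$, there is an open ball $\B\subset\,]0,\infty[\,\times\R^d$ such that, for every $u_0\in\U$, the solution $u$ is Lipschitz continuous on $\B$ but is not of class $\C^1$ on any nonempty open subset of $\B$. More precisely, in every time slice of $\B$ the points where $u(t,\cdot)$ is not differentiable are dense.
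\item[(ii)] If $d=2$, there are times $0<T_1<T_2$ and a bounded set $\Omega\subset\R^2$ such that, for every $u_0\in\U$ and $t\in[T_1,T_2]$, the points of $\Omega$ where $u(t,\cdot)$ is continuous but not differentiable form a set of infinite length.
\end{itemize}
Moreover, there is an integer $d_0$ such that (i) holds for every flux whose derivatives of orders $2,\ldots,d_0+1$ are linearly independent at some point. This includes the Burgers flux in all dimensions $d\geq d_0$.
\end{theorem}

{\bf Proof.} {\bf 1.} Take a curve $p$ satisfying {\bf (A1)--(A3)}, for pattern {\bf A} if $d=2$ and for pattern {\bf B} if $d\geq3$. Let $\F_d$ be the open set of fluxes defined at the end of Section~\ref{s:4}. If $d\ge3$, let $u^\pm$ be as in Lemma~\ref{l:dense}, and call $z^\sharp$ the center of $W$. If $d=2$, let $u^\pm$ be as in steps 2--4 of the proof of Theorem~\ref{t:1}, and set $z^\sharp=0$. In the latter case there is an infinite sequence of labels, with limit $O(\gamma)$, near each of which $\vp_{15}^\pm$ coincide and have a corner.

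Use the time $s=t/\ve$, the variable $\xi=x-s_{15}y$, and call $y'$ the remaining space variables. The equation takes the form (\ref{qG}), with $q\to q_{15}$ in $\C^2$ as $\ve\to0$, and with $|G'|\le c$. For $U$ and $u^\pm$, the boundary of the region of the state 5 is a graph $\xi=\Phi(s,y')$ with Lipschitz constant at most $2$. On the face $15$ its slope is at most $\eta$.

{\bf 2.} Let $X_*=(s_*,\xi_*,y'_*)$ be the point with $t=2$ on the trajectory of the face $15$ of $U$ with label $z^\sharp$. By {\bf (A3)} there is a strictly admissible planar shock
\begin{equation}\label{conv}
\xi-\xi_*~=~\sigma_*(s_*-s),\qquad\qquad\sigma_*>5c,
\end{equation}
with $v_5$ on the left and $v_6$ on the right. For small $\beta>0$, consider the domain of determinacy
$$\D~\doteq~\bigl\{(s,\xi,y')\,;~s\geq0,~~|y'-y'_*|\le c\,(s_*+\beta-s)\bigr\}.$$
In $\D$ and for $s\le s_*$, the graph $\Phi$ of $U$ satisfies $\Phi-\xi_*\le4c(s_*-s)+2c\beta$. Hence the plane (\ref{conv}) lies strictly inside the region of the state 5 for $s<s_*-2\beta$. We fix $\beta$ so small that, for $s\geq s_*-3\beta$, the only face of $U$ in $\D$ is $15$.

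Modify $\bar u_0$ on a neighborhood of the base of $\D$, inserting along (\ref{conv}) a thin profile from $v_5$ to $v_6$. By Lemma~\ref{l:edge}(i), with the direction of $\xi$ reversed, at time $t=\gamma$ this has produced a smooth front $\Sigma$ between the streams $u_5$ and $u_6\doteq u^{v_6}$. We continue $\Sigma$ along its trajectories. In $u^+$ and $u^-$, replace $u_5$ by $u_6$ on the right of $\Sigma$. Within $\D$, the inequalities (\ref{sand}) still hold at $t=\gamma$, and $u^\pm$ are solutions until $\Sigma$ meets the face $15$.

{\bf 3.} We now continue $u^+$ as a supersolution and $u^-$ as a subsolution. Let $J$ be the intersection of $\Sigma$ with the face $15$ of either of them. It is a graph $(s,\xi)=(s_J(y'),\xi_J(y'))$ with Lipschitz constant $\eta$, which we extend to all $y'$.

By {\bf (A3)} we can fix $\lambda_0<v_1<\lambda_1<\lambda_2$, depending only on $p$, so that $q_{15}''>0$ on $[\lambda_0,\lambda_2]$ and the tangent line at $\lambda_2$ lies strictly below $q_{15}$ on $]\lambda_2,v_6]$. Set $T(\lambda)=(1,q'(\lambda),G'(\lambda))$. For $\lambda\in[\lambda_0,\lambda_2]$, the half lines
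$$X+\tau\,T(\lambda),\qquad\quad X\in J,\quad\tau>0,$$
form a Lipschitz graph $\xi=\Phi_\lambda(s,y')$ over $\{s>s_J(y')\}$. Its normal $N_\lambda=(-\partial_s\Phi_\lambda,1,-\nabla_{y'}\Phi_\lambda)$ is orthogonal to $T(\lambda)$, and is within $\eta$ of $(-q'(\lambda),1,0)$. Moreover, $\partial_\lambda\Phi_\lambda=\tau\,N_\lambda\cdot T'(\lambda)$ lies between two positive multiples of $\tau$. Hence the equation $\xi=\Phi_\Lambda(s,y')$ defines a locally Lipschitz function $\Lambda$. It is constant along characteristics, and so it solves (\ref{qG}).

For $s>s_J(y')$ define the barrier to be $u_1$ where $\xi\le\Phi_{\lambda_0}$, and $\max\{u_1,\Lambda\}$ where $\Phi_{\lambda_0}<\xi<\Phi_{\lambda_2}$. This is a locally Lipschitz solution. On the right of $\Phi_{\lambda_2}$ we proceed as follows.
\begin{itemize}
\item For $u^+$, use the stream $u_6$. The function $v\mapsto N_{\lambda_2}\cdot(v,q(v),G(v))$ has a critical point at $\lambda_2$, and is $\C^2$-close to $q_{15}(v)-q'_{15}(\lambda_2)v$. Hence its minimum over $[\lambda_2,u_6]$ is attained at $\lambda_2$. By (\ref{subsup}) we obtain a supersolution.
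\item For $u^-$, use the constant $\lambda_2$ up to the hypersurface $\{X+\tau(1,M,0)\,;~X\in J,~\tau>0\}$, and the stream $u_6$ beyond it. For large $M$, the normal flux on this hypersurface is a decreasing function of the state. By (\ref{subsup}) we obtain a subsolution.
\end{itemize}
By comparison, $u^-\le u\le u^+$ on $\D$ for $t\geq\gamma$.

{\bf 4.} Suppose that $\vp^+_{15}=\vp^-_{15}$ on an open set of labels close to $z^\sharp$. The corresponding portions $J'$ of the two manifolds $J$ coincide, and so do the fans issuing from them. Therefore
\begin{equation}\label{fan}
u\bigl(X+\tau T(\lambda)\bigr)~=~\lambda\qquad\hbox{for}\quad X\in J',\quad\lambda_1<\lambda<\lambda_2,\quad0<\tau<\beta/3.
\end{equation}
These points form an open set, on which $u$ is locally Lipschitz and increases in $\xi$ at a positive rate.

Fix $s$ and $\lambda$. Follow the field $Z_{15}$ up to the smooth front $\Sigma$, and then the direction $T(\lambda)$ up to time $s$. Both are transversal to $\Sigma$. We thus obtain a smooth local diffeomorphism which maps the graph of $\vp_{15}$ onto the level set $\{u(s,\cdot)=\lambda\}$. If $u(s,\cdot)$ is differentiable at a point of (\ref{fan}), its gradient is nonzero, and the level set has a tangent plane there. Then $\vp_{15}$ is differentiable at the label of $X$.

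{\bf 5.} Let $d\geq3$. Take for $\B$ a small ball about $X_*+\frac\beta4T(\frac{\lambda_1+\lambda_2}2)$. For small $\gamma$, it is covered by the points (\ref{fan}) with labels in $W$. In each time slice, the label and $\lambda$ are continuous coordinates. Lemma~\ref{l:dense} and step 4 yield (i).

Let $d=2$ and $\beta/8\le s-s_*\le\beta/4$. As $\lambda$ varies, each corner of $\vp_{15}$ close to $z^\sharp$ produces a curve on which $u(s,\cdot)$ is continuous but not differentiable. These curves are pairwise disjoint, their lengths are bounded below, and there are infinitely many of them. This proves (ii).

{\bf 6.} The open set $\F_3$ contains a polynomial flux $F^*$. Choose $d_0\geq3$ so that its degree is at most $d_0+1$. For any $d\geq3$, the above proof applies to all fluxes close to $(F^*,0,\ldots,0)$. Now let $F$ be as in the last statement of the theorem. As in step 1 of the proof of Theorem~\ref{t:1}, a change of variables brings $F$ arbitrarily close to $(v^2,\ldots,v^{d_0+1},0,\ldots,0)$. Up to affine terms, $(F^*,0,\ldots,0)$ is a linear image of this flux. Since invertible matrices are dense, $F$ is equivalent to a flux for which (i) holds.
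\endproof

\end{document}
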